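\documentclass[12pt,british]{article}
\usepackage{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Linearity of the two-string braid groups of surfaces and of the Atiyah-Kodaira groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $M$ be a compact, connected surface, orientable or not. We prove that the braid group $B_2(M)$ has a faithful finite-dimensional complex representation. The main case is that of a closed surface of negative Euler characteristic. If such a surface is orientable, we also prove that the quotient of the pure braid group $P_2(M)$ by any power of the full twist is linear. It follows that the surface bundles of non-zero signature constructed by Kodaira, Atiyah and Hirzebruch have linear fundamental groups. The representations are twisted Burau representations at a root of unity, and we detect braids by bending the twisting coefficients.
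\end{abstract}

\section{Introduction}\label{sec:intro}

Artin's braid groups~\cite{A} are the fundamental groups of the configuration spaces of the disc~\cite{FoN}, and this description makes sense for any compact, connected surface $M$. Let $F_n(M)$ be the space of ordered $n$-tuples of distinct interior points of $M$. The \emph{pure braid group} is $P_n(M)=\pi_1(F_n(M))$, and the \emph{braid group} is $B_n(M)=\pi_1(F_n(M)/S_n)$. Unless $M$ is the sphere or the projective plane, deleting the last string gives the short exact sequence of Fadell and Neuwirth~\cite{FaN}:
\begin{equation}\label{eq:FN}
1\longrightarrow \pi_1(M\setminus\{x_1,\ldots,x_n\})\longrightarrow P_{n+1}(M)\longrightarrow P_n(M)\longrightarrow 1.
\end{equation}

A basic problem is to decide which structure theorems for Artin's groups remain true on other surfaces. For Artin's combing, which amounts to the splitting of~\eqref{eq:FN}, it was solved by Gon\c{c}alves and Guaschi. If $M$ is closed and $\chi(M)<0$, the sequence splits precisely when $n=1$; see~\cite{GG1} for orientable and~\cite{GG2} for non-orientable surfaces.

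Much less is known about the theorem of Bigelow~\cite{Bi} and Krammer~\cite{Kr} that Artin's groups are \emph{linear}, that is, embed in some $\GL_d(\C)$. It has been transferred to the sphere and the projective plane~\cite{BB,Ba}, and some cases of genus one follow from~\cite{So}. Analogues of the Lawrence-Krammer representation for surfaces of positive genus, with coefficients in non-commutative group rings, are studied in~\cite{AK,BGG,BPS}; see also the survey~\cite{GJ}. To our knowledge, no group $B_n(M)$ with $n\geq2$, $M$ closed and $\chi(M)<0$ has been shown to be linear.

The difficulty is already present for two strings. The splitting of~\eqref{eq:FN} for $n=1$ is of no direct help, since even a semi-direct product of free groups may fail to be linear~\cite{FP}. Moreover, the parameters used by Bigelow and Krammer are not available. Let $B_{1,2}\in P_2(M)$ be the full twist in a disc, and let $M$ be closed and orientable of genus $g\geq2$. The unit tangent bundle of $M$ embeds in $F_2(M)$, so $B_{1,2}^{2g-2}$ is a product of commutators of elements that commute with $B_{1,2}$. On taking determinants on generalised eigenspaces, one finds that the eigenvalues of $B_{1,2}$ in any representation are roots of unity (cf.~\cite{Bu}).

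In this paper, we solve the linearity problem for two strings. The main result is the following.

\begin{thm}\label{th:main}
Let $M$ be a closed, connected surface, orientable or not, with $\chi(M)<0$, and let $d=8(2-\chi(M))$.
\begin{enumerate}[(a)]
\item A subgroup of finite index in $P_2(M)$ embeds in $\PGL_d(\C)$.
\item If $M$ is orientable and $m\geq2$, a subgroup of finite index in $P_2(M)/\langle\!\langle B_{1,2}^m\rangle\!\rangle$ embeds in $\PGL_{md}(\C)$.
\end{enumerate}
\end{thm}

The quotients in~(b) govern the branched coverings of $M\times M$. We thus obtain:

\begin{thm}\label{th:all}\mbox{}
\begin{enumerate}[(a)]
\item For every compact, connected surface $M$, with or without boundary, $B_2(M)$ is linear.
\item Let $M$ be a compact Riemann surface of genus at least two, and let $m\geq 2$. Let $Z\to M\times M$ be a finite, connected branched covering that is unramified outside the diagonal and has ramification index $m$ along every curve lying over the diagonal. Then $\pi_1(Z)$ is linear.
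\end{enumerate}
\end{thm}

Part~(b) covers the surface bundles over surfaces of non-zero signature due to Kodaira~\cite{Ko}, Atiyah~\cite{At} and Hirzebruch~\cite{H}, and the double Kodaira fibrations of Causin and Polizzi~\cite{CP}. Residual properties of the groups of Kodaira fibrations are studied in~\cite{LP}. The homological monodromy of the Atiyah-Kodaira bundles is not faithful even on the fundamental group of the base~\cite{ST}.

The representations come from the action of braids on the homology of a finite cover of $M\setminus\{x_1,x_2\}$, in the spirit of the Long-Moody construction~\cite{L}. The coefficients are the tensor product of a character of finite order and a local system of rank four. We bend this local system along curves, as in~\cite{JM}, with a parameter $t$, and look for a leading term as $t\to\infty$. Shalen used such an argument for amalgamated products~\cite{Sh}. Here the Bass-Serre tree is replaced by a $2$-complex similar to the Deligne complex of~\cite{CD}.

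The new point is the choice of leading term. The largest growth rate is shared by the two strings when they travel equally far, and their contributions may then cancel. We bend with weights $\pm1,\pm\kappa$ and follow the \emph{two} largest growth rates together. With this choice, the angle condition for geodesics in the complex implies the non-vanishing of certain $2\times2$ determinants. Their entries are twisted intersection numbers of arcs, of the kind introduced by Moody~\cite{Mo}.

In Section~\ref{sec:arcs}, we define these determinants. In Section~\ref{sec:bend}, we compute the leading term along a geodesic, assuming that they do not vanish. In Section~\ref{sec:good}, we prove that they do not, by applying the same computation to smaller surfaces. Theorems~\ref{th:main} and~\ref{th:all} are proved in Section~\ref{sec:proofs}.

\section{Arcs, frames and intersection numbers}\label{sec:arcs}

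Fix $m\in\{2,3,\ldots\}\cup\{\infty\}$, and put $\omega=e^{\pi i/m}$ and $\zeta=-\omega$. Thus $\zeta$ is a root of unity different from $1$, and $\zeta=-1$ if $m=\infty$. When $m$ is finite, all surfaces are oriented. Unless stated otherwise, a surface $S$ carries a set $x=\{x_1,x_2\}$ of two interior marked points. Let $R(S)$ be the normal subgroup of $P_2(S)$ generated by the $m$th powers of the full twists in discs containing $x$, with $R(S)=1$ if $m=\infty$. We write $G(S)=P_2(S)/R(S)$.

\subsection*{The graph of arcs}

A \emph{piece} is a compact, connected surface $P$ with a finite, non-empty family of disjoint \emph{exits}. Each exit is a component of $\partial P$ or a closed interval in $\partial P$. An \emph{arc} is an embedded arc from a marked point to an interior point of an exit, meeting $x\cup\partial P$ only at its ends. Arcs are taken up to isotopy, the endpoint being free to slide in the exit.

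A \emph{pair} consists of two disjoint arcs. If both end on the same exit $e$, we retain only the regular neighbourhood of the union of $e$ and the two arcs, and we call the pair a \emph{collar} of $e$. Form the bipartite graph in which each pair is joined to the arcs that occur in it. For a collar of $e$, these are all the arcs in the collar that end on $e$. Let $\Lambda(P)$ be the quotient of this graph by $R(P)$, and let $d$ denote the number of edges in a shortest path.

Two arcs at distance $2$ are, after one of them is translated by $R(P)$, either disjoint or contained in a common collar. Hence:
\begin{enumerate}[(O1)]
\item Arcs ending on different exits are at distance at least $4$, unless they are disjoint modulo $R(P)$.
\item Arcs from the same marked point that are at distance less than $4$ become isotopic when the other marked point is forgotten.
\end{enumerate}

\subsection*{Intersection numbers}

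A \emph{charge} is a complex local system $\eta$ of rank one and finite order on $P\setminus x$, with monodromy $\zeta$ around each marked point. There are countably many charges. A \emph{frame} is a local system $L$ of rank four on $P$, together with a decomposition
\[
L|_e=L^e_1\oplus L^e_2\oplus L^e_{-2}\oplus L^e_{-1}
\]
into flat line bundles along each exit $e$. We require the monodromy along each circular exit to have distinct eigenvalues. Put $\mathcal L=L\otimes\eta$.

The \emph{lasso} of an arc $a$ starts at the exit, follows $a$, goes once around the marked point and returns along $a$. A vector in the fibre of $\mathcal L$ at the endpoint of $a$ makes the lasso into a twisted relative cycle. Let $b$ be another arc, with a different endpoint. Intersect this cycle with $b$, transport the coefficients along $b$ to its endpoint, and add them with the usual signs. This defines a linear map $\ang{b,a}$ between the fibres at the two endpoints.

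If $a$ ends on $e$ and $b$ on $e'$, and if $k,l\in\{1,2\}$, let $\ang{b,a}_{kl}$ be the component of this map from $L^e_{-l}\otimes\eta$ to $L^{e'}_k\otimes\eta$. We regard it as a number by choosing bases of these lines. If $e=e'$ and one endpoint slides past the other, $\ang{b,a}$ changes by a map that preserves the four lines. The numbers $\ang{b,a}_{kl}$ are therefore invariant under isotopy, up to rescaling of the bases.

\begin{lem}\label{lem:local}\mbox{}
\begin{enumerate}[(a)]
\item Let $P$ be a disc and $I$ an interval in $\partial P$, or let $P$ be an annulus and $I$ a boundary circle. Suppose that there are one or two marked points, and take coefficients in a local system of rank one on $P\setminus x$. The lassos of disjoint arcs from the marked points to $I$ form a basis of $H_1(P\setminus x,I)$. Intersection with disjoint arcs from the marked points to $\partial P\setminus I$ gives a basis of the dual space.
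\item The generators of $R(P)$ act trivially on $H_1(P\setminus x,Y;\mathcal L)$ for any subcomplex $Y\subset\partial P$. The same holds on a closed surface.
\item If $P$ is a disc and the arcs $a,b$ end on different exits, their intersection number with coefficients in $\eta$ is non-zero unless they are disjoint modulo $R(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The surface $P\setminus x$ deformation retracts onto the union of $I$ and the lassos. Given disjoint arcs ending on $\partial P\setminus I$, we may choose arcs to $I$ that meet them only at the marked points. The intersection matrix is then diagonal and invertible.

(b) Let $D$ be a disc containing $x$, and let $p\in\partial D$. The half twist $\sigma$ acts on the $2$-dimensional space $H_1(D\setminus x,p;\eta)$ by the Burau matrix. Replacing $\sigma$ by its inverse if necessary, this is
\[
\begin{pmatrix}1-\zeta&1\\ \zeta&0\end{pmatrix},
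\]
with eigenvalues $1$ and $\omega$. If $m$ is finite, its $2m$th power is the identity. Now $L$ is trivial on $D$, and every relative $1$-cycle is homologous to the sum of a chain outside the interior of $D$ and of lassos in $D$. So $\sigma^{2m}$ acts trivially.

(c) Let $a_0$ be the arc that is disjoint from $b$ and has the same endpoint as $a$. Then $a=\sigma^ja_0$ for some $j\in\Z$. Let $J_j$ be the intersection number of $b$ with the lasso of $\sigma^ja_0$. We have $J_0=0$, and $J_1\neq0$ by~(a). The Cayley-Hamilton theorem gives $J_{j+1}=(1+\omega)J_j-\omega J_{j-1}$. Thus $J_j=jJ_1$ if $m=\infty$, and $J_j=J_1(1-\omega^j)/(1-\omega)$ otherwise. In both cases $J_j=0$ only if $\sigma^j\in R(P)$.
\end{proof}

Attach two indices to each vertex of $\Lambda(P)$: an arc $a$ has indices $(a,1)$ and $(a,2)$, and a pair $\{a,a'\}$ has indices $(a,1)$ and $(a',1)$. For vertices $\alpha$ and $\beta$, let
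\[
A(\beta,\alpha)=\bigl(\ang{b,a}_{kl}\bigr)
\]
be the $2\times2$ matrix whose rows are labelled by the indices $(b,k)$ of $\beta$, and whose columns are labelled by the indices $(a,l)$ of $\alpha$. We call $(\alpha,\beta)$ \emph{transverse} if this matrix is invertible. This does not depend on the representatives. Indeed, $R(P)$ has no effect by Lemma~\ref{lem:local}(b), and by Lemma~\ref{lem:local}(a) a different choice of arcs in a collar amounts to an invertible operation on the rows or the columns.

A frame is \emph{good} if the following hold for every charge:
\begin{enumerate}[(G1)]
\item $(\alpha,\beta)$ is transverse whenever $d(\alpha,\beta)\geq4$;
\item $\ang{b,a}_{11}\neq0$ whenever $a$ and $b$ are arcs with $d(a,b)\geq4$.
\end{enumerate}
By isotopy invariance, this is independent of the position of the marked points.

\subsection*{The variety of frames}

Call a piece \emph{open} if some boundary component is not a circular exit. Call it \emph{standard} if its exits are all its boundary circles, and if it is either orientable with four boundary circles or non-orientable with two. The frames on $P$, with a basis chosen in one fibre, form a smooth complex variety $\mathcal R(P)$.

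\begin{lem}\label{lem:irred}
If $P$ is open or standard, then $\mathcal R(P)$ is irreducible.
\end{lem}

\begin{proof}
If $P$ is open, loops around the circular exits form part of a basis of the free group $\pi_1(P)$. So $\mathcal R(P)$ is a product of copies of $\GL_4(\C)$, of the variety of ordered decompositions of $\C^4$ into lines, and of an open subset of $(\C^*)^4$.

If $P$ is standard, $\mathcal R(P)$ is a covering of a Zariski open subset of $\operatorname{Hom}(\pi_1(P),\GL_4(\C))$. Its group is a product of copies of $S_4$, one for each exit. Each exit $e$ belongs to a basis of $\pi_1(P)$, so the monodromy group of the covering surjects onto each factor. In $H_1(P;\Q)$, no other exit is proportional to $e$. Hence there is a sum of four characters that has exactly one double eigenvalue along $e$, and distinct eigenvalues along the other exits. A small loop near this representation exchanges two eigenvalues along $e$ and permutes no others. The conjugates of this transposition generate the factor belonging to $e$. So the monodromy group is the whole product, and $\mathcal R(P)$ is connected.
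\end{proof}

A property holds for a \emph{generic} frame if it holds outside a countable union of proper subvarieties. For example, the eigenvalues along the circular exits of a generic frame are transcendental.

To prove that a generic frame on an open or standard piece is good, it suffices to find, for each $\eta$ and each $(\alpha,\beta)$ with $d(\alpha,\beta)\geq4$, \emph{one} frame for which $(\alpha,\beta)$ is transverse. This gives~(G1) by Lemma~\ref{lem:irred}. It also gives~(G2): if $\ang{b,a}_{11}$ vanished on all of $\mathcal R(P)$, then by relabelling the lines so would every entry of $A(b,a)$.

\section{Analysis of bending along a geodesic}\label{sec:bend}

In this section, $S$ is a connected surface assembled from finitely many pieces and \emph{bands}. To each exit $e$ we attach either a band $e\times[0,1]$, whose other end is attached to another exit, or a band $e\times[0,\infty)$. A band is \emph{rectangular} or \emph{annular} according as $e$ is an interval or a circle. Collapsing the pieces, and the cross-sections of the bands, gives a map $f\colon S\to\Gamma$ onto a metric graph.

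For $\xi\in\Gamma$, let $N_\xi$ be the preimage of a small closed ball about $\xi$. This is a piece, whose exits are the components of its frontier. It is either a slight enlargement of one of the given pieces or a short band with two exits.

\subsection*{The complex $X$}

Let $\widetilde F\to F_2(S)$ be the regular covering with group $G(S)$. For $z=(\xi_1,\xi_2)\in\Gamma\times\Gamma$, put
\[
U_z=F_2(S)\cap(N_{\xi_1}\times N_{\xi_2}),
\]
the balls being disjoint if $\xi_1\neq\xi_2$. A point of $X$ consists of a point $z$ and a component of the preimage of $U_z$ in $\widetilde F$.

Subdivide $\Gamma$ into edges of length $1/3$, and cut the diagonal squares of $\Gamma\times\Gamma$ along the diagonal. Over each open cell the spaces $U_z$ form a trivial family, and for $z'$ near $z$ we may take $U_{z'}\subset U_z$. So $X$ is a connected complex of Euclidean squares and triangles, each mapping isometrically to a cell of $\Gamma\times\Gamma$. The group $G(S)$ acts on it.

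The links of $X$ are as follows. Suppose first that $z=(\xi,\xi)$. A direction at a point of $X$ over $z$ is given by a motion of the marked points in $N_\xi$, which ends with one or both of them heading towards an exit, together with the ratio of their speeds. Pull back the segments leading to the exits by an isotopy that realises the motion. This gives an arc or a pair. Conversely, sliding the points along the arcs recovers the motion. If the two points head for the same exit at the same speed, they lie in one cross-section and are free to braid near it, so only the collar is determined.

The link is therefore a quotient of $\Lambda(N_\xi)$, with edges of length $\pi/4$. Arcs correspond to the directions in which one point is at rest, and pairs to those in which the speeds are equal. Similarly, if $\xi_1\neq\xi_2$, the link is a quotient of the spherical join of two discrete sets, namely the sets of arcs in $N_{\xi_1}$ and in $N_{\xi_2}$, each with one marked point.

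We use the following theorem of Bridson~\cite[Chapter~I.7]{BH}. A connected Euclidean polyhedral complex with finitely many isometry types of cells is a geodesic space. Every geodesic segment is a finite concatenation of straight segments in cells, and at each break point the two directions are at distance at least $\pi$ in the link.

We divide a geodesic in $X$ into \emph{legs}, each with its interior in one open cell, and lift it to $\widetilde F$ in the following way. On a leg from $z$ to $z'$, each point is at rest or moves lengthwise along a band at constant speed. We start this motion just after $z$ and stop it just before $z'$. We then join it to the motion for the next leg by a path lying over $U_{z'}$.

\subsection*{Bending}

Let $\widehat S\to S$ be a covering of finite degree $r$ that is pulled back from a covering of $\Gamma$. A hat will denote a preimage in $\widehat S$. Let $L$ be a local system of rank four on $\widehat S$, framed on each piece. We assume that along a band joining the exits $e$ and $e'$, the line $L^e_k$ continues to $L^{e'}_{-k}$. Each short band then acquires a \emph{band frame}: a sum of four line bundles, labelled $k$ at one exit and $-k$ at the other. We also assume that the eigenvalues around the annular bands are transcendental.

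Fix $0<\kappa<1$, and put $u_{\pm1}=\pm1$ and $u_{\pm2}=\pm\kappa$. For $t>0$, define a new flat connection $L(t)$ on the same vector bundle. It is unchanged on the pieces and on the cross-sections. Transport along a band through a distance $\ell$ away from the exit $e$ is multiplied on $L^e_k$ by $t^{\ell u_k}$. The rules at the two ends of a band agree, and $L(1)=L$.

Let $\eta$ be a charge on $\widehat S\setminus\widehat x$. Let $Y\subset\partial S$ consist of one of the two lengthwise sides of each rectangular band, and put
\[
W_t=H_1\bigl(\widehat S\setminus\widehat x,\widehat Y;L(t)\otimes\eta\bigr).
\]
A motion of the marked points extends to an isotopy of $S$, which lifts to $\widehat S$ and carries $\eta$ along. It induces an isomorphism between the spaces $W_t$ at its two ends, which we call \emph{transport}. By Lemma~\ref{lem:local}(b), transport depends, up to a scalar, only on the endpoints of the lifted motion in $\widetilde F$.

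A cross-section that avoids $x$ has zero twisted homology relative to $Y$. Indeed, it is an interval relative to one endpoint, or a circle whose monodromy does not have the eigenvalue $1$. If we cut $S$ along such cross-sections, the Mayer-Vietoris sequence therefore gives
\begin{equation}\label{eq:sum}
W_t=\bigoplus_N W_t(N),
\end{equation}
where $N$ runs over the parts. A band without marked points contributes zero. A band with $j$ marked points contributes four summands, one for each line, and each has dimension $jr$ by Lemma~\ref{lem:local}(a).

Suppose that $x\in U_z$. The only parts that contribute to~\eqref{eq:sum} are the $N_\xi$ for which $\xi$ is a coordinate of $z$ or the image of one of the given pieces. Over each of them, there is a unique isomorphism $L(t)\cong L$ that is the identity over $f^{-1}(\xi)$. Together these define an isomorphism $\iota_z\colon W_t\to W_1$, which commutes with transport within $U_z$.

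Now consider a leg from $z$ to $z'$, on which $x_i$ travels a distance $\ell_i$ in $\Gamma$. Cut out a thin band around each moving point, and label its lines so that $L(t)$ multiplies the line $k$ by $t^{\ell u_k}$ in the direction of motion. If the two points travel in the same cross-section, there is only one such band, and $\ell_1=\ell_2$. Transport slides the chains in the thin bands along, and does not affect the other summands of~\eqref{eq:sum}.

With respect to $\iota_z$ and $\iota_{z'}$, transport along the leg is thus $t^D$ followed by the transport for $t=1$. Here $D$ acts by $\ell_iu_k$ on the $k$th summand of the band of $x_i$, and by zero on the rest. In particular, $D$ has trace zero. If we identify the spaces $W_1$ along a geodesic with $n$ legs by means of transport for $t=1$, the total transport becomes
\begin{equation}\label{eq:product}
T(t)=t^{D_n}\cdots t^{D_1}.
\end{equation}

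Call a leg \emph{single}, \emph{critical} or \emph{double} according as $\min(\ell_1,\ell_2)/\max(\ell_1,\ell_2)$ is less than, equal to or greater than $\kappa$. On a leg that is not critical, the $2r$ largest eigenvalues of $D$ are positive and strictly larger than the others. Let $E$ be the sum of their eigenspaces, and let $\Pi$ be the spectral projection onto $E$. For a single leg, $E$ consists of the summands $1$ and $2$ of the faster point. For a double leg, it consists of the summand $1$ of both points.

\begin{prop}\label{prop:bend}
Suppose that the frames on the pieces of $\widehat S$ and the band frames are all good. Consider a geodesic of positive length in $X$, with $n$ legs, none of which is critical. Then the determinant of $\Pi_nT(t)\colon E_1\to E_n$ is $t^w(c+o(1))$ as $t\to\infty$, where $w>0$ and $c\neq0$.
\end{prop}

\begin{proof}
If $w_j$ is the trace of $D_j$ on $E_j$, then
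\[
\textstyle\bigwedge^{2r}t^{D_j}=t^{w_j}\bigl(\bigwedge^{2r}\Pi_j+o(1)\bigr).
\]
By~\eqref{eq:product}, it suffices to show that each map $\Pi_{j+1}\colon E_j\to E_{j+1}$ is invertible. Let $z=(\xi_1,\xi_2)$ lie under the break point between these legs. The map is a direct sum over the sheets of $\widehat S$ above $N_{\xi_1}$ and $N_{\xi_2}$, so we may work on one sheet.

\smallskip\noindent(a) \emph{Suppose that $\xi_1=\xi_2=\xi$.} The incoming leg, reversed, and the outgoing leg define two points of $\Lambda(N_\xi)$ at angular distance at least $\pi$. For a single leg, replace the point by the arc of the faster string. For a double leg, replace it by the adjacent pair. Call the resulting vertices $\alpha$ and $\beta$ respectively.

Put $\theta=\arctan\kappa$, so that $0<\theta<\pi/4$. A point has moved by less than $\theta$ in the single case, and by less than $\pi/4-\theta$ in the double case. If $\alpha$ and $\beta$ are of the same kind, their angular distance exceeds $\pi/2$, and $d(\alpha,\beta)$ is even. If they are of different kinds, their angular distance exceeds $3\pi/4$. In either case $d(\alpha,\beta)\geq4$, so $A(\beta,\alpha)$ is invertible.

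It remains to identify this matrix with our map. Since the exits have zero homology relative to $Y$, a lasso can be closed up within its exit to give a class in $W_1(N_\xi)$. The closing chain has coefficients in the same line as the end of the lasso, so it contributes nothing to the numbers $\ang{b,a}_{kl}$.

Consider a moving point just before the break. If the other point does not lie between it and its exit, Lemma~\ref{lem:local}(a) shows that its lasso, with coefficients in $L^e_{-l}$, spans the summand $l$ of its thin band. If the other point does lie in between, that point is the faster one. The lasso then spans this summand modulo the summand $l$ of the faster point, and the latter belongs to $E_j$ whenever the former does. If the points share a cross-section, their two lassos span the common summand $l$.

In every case, the lassos that index the columns of $A(\beta,\alpha)$ form a basis of $E_j$. Apply the second half of Lemma~\ref{lem:local}(a) in the same way just after the break. It shows that the intersection functionals that index the rows vanish on the kernel of $\Pi_{j+1}$, and form a basis of the dual of $E_{j+1}$. So $A(\beta,\alpha)$ is a matrix of $\Pi_{j+1}\colon E_j\to E_{j+1}$.

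\smallskip\noindent(b) \emph{Suppose that $\xi_1\neq\xi_2$.} Two points at distance $\pi$ in a spherical join of discrete sets have the same latitude, and differ in each coordinate that is present. So the speeds do not change, and for each moving point the incoming arc $a$ and the outgoing arc $b$ are not isotopic. Our map is given by $A(b,a)$ for the faster point if the legs are single. If they are double, it is diagonal, with the two numbers $\ang{b,a}_{11}$ as its entries.

To apply goodness in the piece containing $a$ and $b$, add a second marked point close to its boundary. Join this point to the boundary by a short segment that misses $a\cup b$, and modify $\eta$ by $\zeta$ across the segment. This does not change $\ang{b,a}$, and now $d(a,b)\geq4$ by~(O2). The result follows from~(G1) and~(G2).
\end{proof}

\section{Generic frames are good}\label{sec:good}

\begin{prop}\label{prop:good}
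A generic frame on an open or standard piece is good. Band frames on rectangles are good, as are band frames on annuli with transcendental eigenvalues.
\end{prop}

\begin{proof}
Fix a charge, and vertices $\alpha,\beta$ with $d(\alpha,\beta)\geq4$. Together they involve two, three or four arcs. We say that an exit is \emph{used} as many times as there are such arcs ending on it.

\medskip\noindent(a) \emph{An exit of a disc or annulus that is used at least twice.} Let $P$ be a disc with an exit $e$ that is an interval, or an annulus with a circular exit $e$. The lines $L^e_k$ extend over $P$. Assume that:
\begin{enumerate}[(i)]
\item at every other exit $e'$, the projections $L^e_{-1}\to L^{e'}_1$ and $L^{e'}_{-1}\to L^e_1$ are non-zero;
\item if exactly one of two arcs $a,b$ ends on $e$, and they are not disjoint modulo $R(P)$, then $\ang{b,a}$ is non-zero on each $L^e_k\otimes\eta$.
\end{enumerate}
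We claim that $(\alpha,\beta)$ is transverse if $e$ is used at least twice. The exit $e$ has only one collar $c_e$. It is adjacent to every arc ending on $e$, and so lies within distance $3$ of every arc.

If $\alpha=c_e$, then $\beta$ must be a pair with no arc ending on $e$. By~(i), $A(\beta,\alpha)$ is, up to non-zero factors in its rows, the intersection matrix with coefficients in $L^e_{-1}\otimes\eta$. This is invertible by Lemma~\ref{lem:local}(a) with $I=e$. The case $\beta=c_e$ is the same, with coefficients in $L^e_1\otimes\eta$. Here $I$ is the other boundary circle of the annulus, or an interval containing the other exits of the disc.

Otherwise, $\alpha$ and $\beta$ each have exactly one arc ending on $e$, say $a$ and $b$. Since $d(a,b)\leq2$, both vertices are pairs, say $\alpha=\{a,a'\}$ and $\beta=\{b,b'\}$. As $L$ splits, $\ang{b,a}_{11}=0$. Now $b$ is the only arc to $e$ that is disjoint from $b'$. So if $a$ and $b'$ were disjoint modulo $R(P)$, we would have $a=b$ in $\Lambda(P)$, and $d(\alpha,\beta)\leq2$. Thus $\ang{b',a}_{11}\neq0$ by~(i) and~(ii). Similarly $\ang{b,a'}_{11}\neq0$, and the claim follows.

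Condition~(i) holds for generic frames and for band frames. A band frame that satisfies~(ii) is good. Indeed, the only case not covered by the claim is that of two arcs ending on opposite exits, and then $A(b,a)$ is diagonal, with non-zero diagonal entries.

\medskip\noindent(b) \emph{Discs.} Condition~(ii) holds by Lemma~\ref{lem:local}(c). So band frames on rectangles are good, and for a generic frame we may assume that no exit is used twice. Trivialise $L$. The vectors and covectors that index the columns and the rows of $A(\beta,\alpha)$ can then be chosen independently. Each entry is the value of a covector on a vector, multiplied by the scalar intersection number $J(b,a)$ of Lemma~\ref{lem:local}(c).

Suppose that $\alpha$ or $\beta$ is an arc. Since the graph is bipartite, every arc of $\alpha$ is at distance at least $4$ from every arc of $\beta$. The factors $J(b,a)$ are thus non-zero, and they only rescale rows or columns of a generic matrix.

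Suppose that both are pairs, and let $a_i,b_i$ be their arcs starting from $x_i$. The determinant is
\[
J(b_1,a_1)J(b_2,a_2)\,p_{11}p_{22}-J(b_1,a_2)J(b_2,a_1)\,p_{12}p_{21},
\]
where $(p_{ij})$ is a generic matrix. Arcs from the same point are never disjoint, so the first coefficient is non-zero. Hence a generic frame on an open disc is good.

\medskip\noindent(c) \emph{Cutting.} Let $P$ be an open piece. Cut it along a properly embedded interval that misses the exits, and regard the two sides of the cut as new exits. Suppose that generic frames on the resulting pieces are good, together with the band frames at their exits. We claim that a generic frame on $P$ is good.

Insert a rectangular band at the cut, and attach an infinite band to each exit of $P$. This gives a surface $S$ and a complex $X$ as in Section~\ref{sec:bend}, with $r=1$. Choose generic frames on the pieces and glue them along the new band. It suffices to show that $(\alpha,\beta)$ is transverse for the frame $L(t)|_P$, for some $\kappa$ and large $t$.

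If we regard all of $P$ as one piece, the corresponding complex $C$ is the Euclidean cone over $\Lambda(P)$. Collapsing the finite edge of $\Gamma$ induces a $1$-Lipschitz map $q\colon X\to C$. Slide the marked points along the arcs of $\alpha$, and then move them out along the infinite bands, at equal speeds if $\alpha$ is a pair. Do the same for $\beta$. For each $s>0$, this gives points of $X$ above $s\alpha$ and $s\beta$ at distance at most $2s+c$ from each other, where $c$ is independent of $s$. Let $\gamma$ be a geodesic between them, with unit speed.

Let $y\in C$ be at distance $\rho$ from the apex, and let $\varphi$ be the angle between $y$ and $\alpha$, truncated at $\pi$. The function $h(y)=\rho\cos\varphi$ is $1$-Lipschitz, and
\begin{equation}\label{eq:cone}
\operatorname{dist}(y,s\alpha)^2=(s-h(y))^2+\rho^2\sin^2\varphi.
\end{equation}
Since $d(\alpha,\beta)\geq4$, the function $hq\gamma$ decreases from $s$ to $-s$ in time at most $2s+c$. So there is a time $\tau\in[s/4,s/2]$, interior to a leg, at which its derivative is at most $-1+4c/s$. Moreover, $y=q\gamma(\tau)$ satisfies
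\[
\operatorname{dist}(y,s\alpha)\leq\tau\qquad\text{and}\qquad s-\tau\leq h(y)\leq s-\tau+c.
\]
For large $s$, equation~\eqref{eq:cone} gives $\rho^2\sin^2\varphi\leq cs$, while $\rho\cos\varphi\geq s/2$. Thus $\varphi\to0$ as $s\to\infty$.

Near the ray through $\alpha$, the function $h$ has a simple form. If $\alpha$ is an arc, $h$ is the height of its marked point in the infinite band. If $\alpha$ is a pair, $h$ is the sum of the two heights divided by $\sqrt2$. The estimate on the derivative therefore shows that the velocity at time $\tau$ tends to the inward velocity along $\alpha$.

Take $s$ large, and let $\kappa\in[1/3,2/3]$. If $\alpha$ is an arc, the leg at time $\tau$ is single. Its faster point is the point of $\alpha$, which moves inwards and lies further out than the other point. If $\alpha$ is a pair, the leg is double, and both points move inwards. In both cases, transport to the original configuration takes the space $E$ of this leg to the span of the lassos that index the columns of $A(\beta,\alpha)$.

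Arguing from the other end of $\gamma$, we find a later time $\tau'$ with the corresponding property for $\beta$: transport takes the kernel of $\Pi$ to the common kernel of the functionals that index the rows. Choose $\kappa$ so that no leg is critical. Proposition~\ref{prop:bend}, applied to $\gamma|_{[\tau,\tau']}$, now shows that $A(\beta,\alpha)$ is invertible for $L(t)|_P$ when $t$ is large.

\medskip\noindent(d) \emph{Shrinking an exit.} Let $P$ be an open annulus or a standard piece, and let $e$ be a circular exit that is used at most once. Let $P'$ be the open piece obtained by shrinking $e$ to an interval, which contains the endpoint of the arc on $e$ if there is one. There is a map of graphs $\Lambda(P')\to\Lambda(P)$, so $d(\alpha,\beta)\geq4$ also in $\Lambda(P')$.

Suppose that a generic frame on $P'$ is good, and choose one whose monodromy along $e$ has distinct eigenvalues. If $e$ is not used, any ordering of the eigenlines gives a frame on $P$ for which $(\alpha,\beta)$ is transverse.

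If $e$ is used once, $\det A(\beta,\alpha)$ depends on the decomposition at $e$ only through one vector, one covector, or the exterior product of two vectors or of two covectors. It is a linear function of this datum, and is not identically zero. It is therefore non-zero on one of the basis elements formed from an eigenbasis of the monodromy. Ordering the eigenlines accordingly, we again obtain a frame on $P$ for which $(\alpha,\beta)$ is transverse.

\medskip\noindent(e) \emph{Open pieces.} An annulus without circular exits can be cut into a disc, and all the bands involved are rectangular. So its generic frame is good, by~(b) and~(c).

Now let $a$ and $b$ be arcs in an annulus that end on different boundary circles and are not disjoint modulo $R(P)$. Then $\ang{b,a}$ is obtained by substituting the monodromy of $L$ into a Laurent polynomial $J$ with algebraic coefficients. Replace the exits by two intervals around the endpoints. By~(O1) and the case just treated, $J\neq0$. Hence $J$ has no transcendental root, and condition~(ii) of~(a) holds whenever the eigenvalues are transcendental. This proves the assertion about annular bands. Together with~(a) and~(d), it also shows that a generic frame on an open annulus with a circular exit is good.

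Every other open piece that is not a disc can be cut, along an interval missing the exits, into one or two open pieces whose fundamental groups have smaller rank. By~(c) and induction, a generic frame on every open piece is good.

\medskip\noindent(f) \emph{Standard pieces.} By~(d) and~(e), we may assume that every exit is used at least twice. In particular, the case in which $\alpha$ and $\beta$ are arcs is settled, and with it~(G2). The piece must now be non-orientable, so that $m=\infty$, and each of its two exits $e,e'$ is used exactly twice. There are two possibilities.

Suppose first that $\alpha$ is a collar of $e$ and $\beta$ is a collar of $e'$. Let $L$ be a sum of four generic characters, one of which, $\psi$, serves both as $L^e_{-1}$ and as $L^{e'}_1$. The entries of $A(\beta,\alpha)$ are Laurent polynomials in the coordinates of $\psi$, whose coefficients are algebraic integers. Each crossing between two arcs contributes a multiple of $1-\zeta=2$, since the lasso passes it twice. If the two arcs start at the same point, the small loop of the lasso contributes in addition a monomial whose coefficient is a root of unity. So the determinant is congruent modulo $2$ to such a monomial, and is not zero.

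Suppose finally that $\alpha=\{a,a'\}$ and $\beta=\{b,b'\}$, where $a,b$ end on $e$ and $a',b'$ end on $e'$. If $a$ and $b'$ are disjoint, the determinant is $\ang{b,a}_{11}\ang{b',a'}_{11}$. The arcs $a$ and $b$ start at the same point and both miss $b'$. If they became isotopic on forgetting the other point, they would be isotopic in the complement of $b'$, and we would have $d(\alpha,\beta)\leq2$. So $d(a,b)\geq4$ by~(O2). In the same way $d(a',b')\geq4$, and the determinant is generically non-zero by~(G2). The case in which $a'$ and $b$ are disjoint is symmetric.

By~(O1), there remains the case in which $d(a,b')\geq4$ and $d(a',b)\geq4$. Suppose that the determinant vanishes on all of $\mathcal R(P)$. By exchanging the labels $1,2$ at $e$, and the labels $-1,-2$ at $e'$, we obtain
\[
\ang{b,a}_{k1}\,\ang{b',a'}_{1l}=\ang{b,a'}_{kl}\,\ang{b',a}_{11}\qquad\text{for all }k,l\in\{1,2\}.
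\]
The matrix on the left has rank at most one. The matrix on the right is $\ang{b',a}_{11}A(b,a')$, which is generically invertible by the case of two arcs. This contradiction completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{th:main} and~\ref{th:all}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $m=\infty$ and $r=2$ for part~(a), and $r=2m$ for part~(b). We must embed a subgroup of finite index in $G(M)$ in the projective linear group of degree $4r(2-\chi(M))$.

If $M$ is orientable, choose two disjoint simple closed curves with connected complement. If it is not, choose one two-sided simple closed curve with connected, non-orientable complement. These exist because $\chi(M)<0$. Then $M$ is the union of a standard piece $Q$ and of annular bands, and $\Gamma$ is a bouquet of one or two circles. Let $\widehat M\to M$ be the cyclic covering of degree $r$ in which each circle of $\Gamma$ maps to $1\in\Z/r\Z$. It contains copies $Q_j$ of $Q$, for $j\in\Z/r\Z$, and its bands join consecutive copies.

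The bands define an involution of $\partial Q$, and this extends to a homeomorphism $\nu$ of $Q$. Indeed, if $M$ is orientable, the involution reverses the boundary orientation of every circle. If $M$ is not, every homeomorphism of $\partial Q$ extends.

Choose a generic frame on $Q$, and place it on the $Q_j$ with $j$ even. On the other copies, place its pull-back by $\nu$, with the labels negated. These frames match along the bands and give a local system $L$ on $\widehat M$. By Proposition~\ref{prop:good}, we may assume that both frames and all the band frames are good.

The set $\widehat x$ has $2r$ points and $\zeta^{2r}=1$, so there is a charge $\eta$ on $\widehat M\setminus\widehat x$. Its orbit under $P_2(M)$ is finite, as there are only finitely many characters of a given order. Its stabiliser contains $R(M)$, and maps onto a subgroup $G'$ of finite index in $G(M)$. An isomorphism between charges is unique up to a scalar. So transport defines a homomorphism
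\[
\rho_t\colon G'\longrightarrow\PGL(W_t).
\]
The twisted homology of $\widehat M\setminus\widehat x$ vanishes in degree $2$, and in degree $0$ because $\zeta\neq1$. Hence $\dim W_t=4r(2-\chi(M))$.

Choose the base configuration to lie over a point $p$ in the interior of a $2$-cell of $X$, with image $z\in\Gamma\times\Gamma$, and identify $W_t$ with $W_1$ by $\iota_z$. For each $g\in G'$ with $gp\neq p$, choose a geodesic from $p$ to $gp$. These geodesics have countably many legs in all, so we may fix $\kappa$ so that none is critical.

For such a $g$, extend the lift of its geodesic at both ends by paths over $U_z$, so as to obtain a braid representing $g$. Then $\rho_t(g)$ is represented by $CT(t)$, where $T(t)$ is given by~\eqref{eq:product}, and $C$ is invertible and independent of $t$. The determinant of this matrix is independent of $t$, since each $D_j$ has trace zero. By Proposition~\ref{prop:bend}, its entries are unbounded as $t\to\infty$. So it is not a scalar matrix for all $t$. Its entries are real analytic in $t$, and it is therefore scalar for only countably many values of $t$.

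We may thus fix $t$ such that the kernel $K$ of $\rho_t$ is contained in the stabiliser of $p$. This stabiliser is the image of $\pi_1(U_z)\cong\Z^2$, and it injects into $\pi_1(M)\times\pi_1(M)$ under the natural surjection from $G(M)$. So $K$ is isomorphic to an Abelian normal subgroup of a subgroup of finite index in $\pi_1(M)\times\pi_1(M)$. The group of a closed hyperbolic surface has no non-trivial Abelian normal subgroup. Both projections of $K$ are therefore trivial, and $\rho_t$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
The group $\PGL_d(\C)$ is linear by its adjoint representation, and a group with a linear subgroup of finite index is linear by induction of representations. So the groups in Theorem~\ref{th:main} are linear.

\smallskip\noindent(a) It suffices to treat $P_2(M)$, which has index two in $B_2(M)$. Theorem~\ref{th:main}(a) covers the closed surfaces with $\chi(M)<0$.

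If $M$ is the disc, then $P_2(M)\cong\Z$. If $M$ is any other surface with boundary, attach a one-holed torus to each boundary circle to obtain a closed surface $M'$ with $\chi(M')<0$. Both $\pi_1(M)\to\pi_1(M')$ and $\pi_1(M\setminus\{x_1\})\to\pi_1(M'\setminus\{x_1\})$ are injective. By~\eqref{eq:FN}, $P_2(M)$ embeds in $P_2(M')$.

The four remaining cases are classical. For the sphere and the projective plane, $P_2(M)$ is finite (see~\cite{GJ}). For the torus and the Klein bottle, the kernel in~\eqref{eq:FN} is a free group $F$ of rank two. It has trivial centre, so $P_2(M)$ embeds in $\operatorname{Aut}(F)\times\pi_1(M)$. The group $\operatorname{Aut}(F)$ is linear by~\cite{DFG,Kr}, and $\pi_1(M)$ is virtually Abelian.

\smallskip\noindent(b) Let $Z^\circ\subset Z$ be the preimage of $F_2(M)$. Then $\pi_1(Z^\circ)$ has finite index in $P_2(M)$. The meridians of the diagonal are the conjugates of $B_{1,2}$. By the hypothesis on ramification, the meridians of $Z\setminus Z^\circ$ are exactly the conjugates of $B_{1,2}^m$ in $P_2(M)$. They generate the kernel of the surjection $\pi_1(Z^\circ)\to\pi_1(Z)$. So $\pi_1(Z)$ is a subgroup of $P_2(M)/\langle\!\langle B_{1,2}^m\rangle\!\rangle$, and Theorem~\ref{th:main}(b) applies.
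\end{proof}

\begin{rem}
We do not settle the linearity of $B_n(M)$ for $n\geq3$ and $\chi(M)<0$. The restriction to two strings enters in two essential ways. It makes the links of $X$ graphs, which is used in the proof of Proposition~\ref{prop:bend}. It is also needed for Lemma~\ref{lem:local}(c), whose analogue for many strings fails because the Burau representation is not faithful~\cite{Mo}.
\end{rem}

\end{document}
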